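# Shelah's colouring principle Pr₁(λ⁺, λ⁺, λ⁺, λ) can fail

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda$ be a regular uncountable cardinal below a supercompact cardinal. We force, without adding sequences of length less than $\lambda$, a positive partition relation at $\lambda^+$ that refutes $\mathrm{Pr}_1(\lambda^+,\lambda^+,2,\lambda)$. When $\lambda=\mu^+$ with $\mu$ singular, we also refute $\mathrm{Pr}_1(\lambda^+,\lambda^+,2,\mu)$. This settles three questions of Shelah. In particular, $\mathrm{Pr}_1(\aleph_2,\aleph_2,\aleph_2,\aleph_1)$ is independent of ZFC + CH, relative to a supercompact cardinal.

## 1. Introduction

The principle $\mathrm{Pr}_1(\kappa,\kappa,\theta,\chi)$ asserts that there is $c:[\kappa]^2\to\theta$ with the following property. For every $\sigma<\chi$, every family of $\kappa$ pairwise disjoint subsets of $\kappa$ of order type $\sigma$, and every $\tau<\theta$, there are members $a<b$ of the family with $c[a\times b]=\{\tau\}$. Here $a<b$ means that every element of $a$ is below every element of $b$.

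Shelah [13] proved $\mathrm{Pr}_1(\mu^{++},\mu^{++},\mu^{++},\mu)$ in ZFC for regular $\mu$, and thereby showed that the $\aleph_2$-chain condition is not productive. He asked whether the last parameter can be improved.

1. Does $\mathrm{Pr}_1(\aleph_2,\aleph_2,\aleph_2,\aleph_1)$ hold, or at least $\mathrm{Pr}_1(\aleph_2,\aleph_2,2,\aleph_1)$? [14, §0]
2. Does $\mathrm{Pr}_1(\lambda^+,\lambda^+,\lambda^+,\lambda)$ hold for inaccessible $\lambda$? [13, Question 2.3(1)]
3. Does $\mathrm{Pr}_1(\mu^{++},\mu^{++},\mu^{++},\mu)$ hold for singular $\mu$? [13, Question 2.3(2)]

The first two questions form the Open Problem of Rinot and Zhang [11].

**Previous results.** Rinot [9] proved $\mathrm{Pr}_1(\lambda^+,\lambda^+,\lambda^+,\chi)$ for all regular $\chi<\lambda$ with $\lambda$ regular. For regular uncountable $\lambda$, the full principle $\mathrm{Pr}_1(\lambda^+,\lambda^+,\lambda^+,\lambda)$ follows from each of:

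- the stick principle at $\lambda^+$, and hence $2^\lambda=\lambda^+$ (Rinot–Zhang [10]);
- a nonreflecting stationary subset of $\lambda^+$ consisting of ordinals of cofinality $<\lambda$ (Shelah [15]);
- $\square(\lambda^+)$ (Rinot–Zhang [11]).

Todorčević derived a weak form of the first statement from CH; see [11]. To my knowledge, no model in which any of the three statements fails was known.

**New results.**

**Theorem.** *Let $\lambda$ be regular and uncountable, and let $\kappa>\lambda$ be supercompact with $2^\kappa=\kappa^+$. There is a $\lambda$-directed closed, $\kappa^+$-c.c. forcing after which $\kappa=\lambda^+$, $\lambda^{<\lambda}=\lambda$, and the following hold.*

**(A)** *For every $c:[\lambda^+]^2\to2$, either*

- *there is a $1$-homogeneous set of size $\lambda^+$, or*
- *there are an unbounded $Z\subseteq\lambda^+$ and sets $b_\gamma\in[\lambda^+\setminus\gamma]^{<\lambda}$, for $\gamma<\lambda^+$, such that for every $\alpha\in Z\cap\gamma$ some $\beta\in b_\gamma$ has $c(\alpha,\beta)=0$.*

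**(B)** *$\mathrm{Pr}_1(\lambda^+,\lambda^+,2,\lambda)$ fails.*

**(C)** *If $\lambda=\mu^+$ with $\mu$ singular, then $\mathrm{Pr}_1(\mu^{++},\mu^{++},2,\mu)$ fails.*

**(D)** *If $\lambda$ is measurable in the extension, then $\lambda^+\to(\lambda^+,\lambda\cdot2+1)^2$.*

The hypothesis $2^\kappa=\kappa^+$ can be arranged by a $\lambda$-directed closed preparation [5]. Inaccessibility of $\lambda$ is preserved. If $\lambda$ is first made indestructibly supercompact [5], it stays supercompact, so (D) is not vacuous.

All three of Shelah's statements hold in $L$, so **all three are independent of ZFC**, relative to a supercompact cardinal. By [11], a failure makes $\lambda^+$ weakly compact in $L$, so some large cardinal is necessary. I do not determine the exact consistency strength.

Statement (A) is the analogue at $\lambda^+$ of Todorčević's relation $\omega_1\to(\omega_1,(\omega_1;\mathrm{fin}\,\omega_1))^2$ [16]. Statement (D) goes beyond the Erdős–Rado relation $\lambda^+\to(\lambda^+,\lambda+1)^2$ for $\lambda=\lambda^{<\lambda}$ [3], which Hajnal [4] showed to be optimal under GCH.

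**Method and credit.** One step of our argument resembles the proof of Theorem 1.2 of Shafir and Shelah [12] on entangled orders. There, two conditions of size $<\lambda$ with the same Mostowski collapse are amalgamated, and the relations that neither has decided are used to realize a prescribed pattern between the two copies.

We also amalgamate a condition with a copy of itself in a prescribed pattern. Our relations are given by arbitrary names, so deciding one may decide others. We therefore proceed one point at a time, in increasing order, and make the points so sparse that each step leaves the next one free.

The use of a collapsed large cardinal comes from Laver and Shelah [6]. We also use Magidor's models [7], Mitchell's strong genericity [8], the separation of points by clubs from Abraham, Rubin and Shelah [1], and side conditions active on only part of an iteration, as in Asperó and Mota [2].

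## 2. Thick colourings

Fix $\lambda$ and $\kappa$ as in the Theorem. *Small* means of size less than $\lambda$. Stronger conditions are lower in the forcing order. A *colouring* is a map $[\kappa]^2\to2$.

Given a colouring $c$, a set $b\subseteq\kappa\setminus\gamma$ *covers* $Y\subseteq\gamma$ if for every $\alpha\in Y$ some $\beta\in b$ has $c(\alpha,\beta)=0$.

For an infinite cardinal $\chi\le\lambda$, call $c$ **$\chi$-thick** if for every unbounded $Z\subseteq\kappa$ there is $\gamma<\kappa$ such that no $b\in[\kappa\setminus\gamma]^{<\chi}$ covers $Z\cap\gamma$. *Thick* means $\lambda$-thick.

Thus (A) says that every thick colouring has a $1$-homogeneous set of size $\kappa$. The constant colouring $1$ is thick. Among models with the same small sets of ordinals, $\chi$-thickness passes down to any inner model containing $c$.

**Lemma 1.** *If $\kappa=\lambda^+$ and $c$ witnesses $\mathrm{Pr}_1(\kappa,\kappa,2,\chi)$, then $c$ is $\chi$-thick.*

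*Proof.* Let $Z$ and $\langle b_\gamma\rangle$ be a counterexample. Choose $\alpha_i\in Z$ for $i<\kappa$ so that the sets $x_i=\{\alpha_i\}\cup b_{\alpha_i}$ satisfy $x_i<x_j$ for $i<j$. Then $0\in c[x_i\times x_j]$ whenever $i<j$. Some $\kappa$ of these sets have the same order type, which is below $\chi$. This contradicts the choice of $c$. ∎

**Proof of (B) from (A).** A witness is thick by Lemma 1. It therefore has a $1$-homogeneous set of size $\kappa$, whose singletons omit the colour $0$. ∎

**Proof of (D) from (A).** Suppose $c$ has no $1$-homogeneous set of size $\kappa$, and take $Z$ and $b_\gamma$ from (A). By the Erdős–Rado relation, $Z$ contains a $0$-homogeneous set $Y$ of type $\lambda$. Fix a uniform $\lambda$-complete ultrafilter $\mathcal U$ on $Y$, and let
$$B=\{\beta>\sup Y:\{\alpha\in Y:c(\alpha,\beta)=0\}\in\mathcal U\}.$$
Each $b_\gamma$ with $\gamma>\sup Y$ meets $B$, so $B$ is unbounded.

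For $\delta>\sup Y$ of cofinality $\lambda$, put $\beta^\delta=\min(B\setminus\delta)$. Try to choose increasing sequences $\alpha_i\in Y$ and $\beta_i\in B\cap\delta$, for $i<\lambda$, which together with $\beta^\delta$ form a $0$-homogeneous set. Make the choices in the order $\alpha_0,\beta_0,\alpha_1,\dots$. Each $\alpha_i$ can be chosen, by completeness of $\mathcal U$. If the construction succeeds for some $\delta$, we are done.

Otherwise it always stops at a small sequence. By Fodor's lemma and $\lambda^{<\lambda}=\lambda$, this is the same sequence for $\kappa$ many $\delta$. Thin these out so that $\delta<\delta'$ implies $\beta^\delta<\delta'$. Some such pair has $c(\beta^\delta,\beta^{\delta'})=0$. Then $\beta^\delta$ continues the construction for $\delta'$, a contradiction. ∎

## 3. The forcing

### Notation

Conditions are sets of *atoms* of four kinds:

- $\mathrm{col}(\gamma,i,\rho)$, for $\rho<\gamma<\kappa$ and $i<\lambda$. It says that the generic map from $\lambda$ onto $\gamma$ sends $i$ to $\rho$.
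- $\mathrm{mark}(\gamma,\zeta)$, $\mathrm{pick}(\gamma,\zeta)$ and $\mathrm{ban}(\gamma,\zeta)$, for $\lambda<\gamma<\kappa$ and $\zeta<\kappa^+$.

We call $\gamma$ the *height* and $\zeta$ the *coordinate*. Collapse atoms have coordinate $-1$. Two distinct atoms *conflict* if they are collapse atoms with the same $(\gamma,i)$, or non-collapse atoms with the same $(\gamma,\zeta)$.

The picks at coordinate $\zeta$ will form a homogeneous set. Marks record elementary submodels. Bans keep the marks and picks sparse.

For a set $p$ of atoms, its *stem* $\mathrm{st}(p)$ consists of its atoms other than bans, and $p{\restriction}\zeta$ consists of its atoms of coordinate $<\zeta$.

A *colouring name* over a poset is a family $\dot d=\langle W(\alpha,\beta):\alpha<\beta<\kappa\rangle$ of antichains. It names the colouring with $d(\alpha,\beta)=1$ exactly when the generic filter meets $W(\alpha,\beta)$. A set $s$ of atoms **certifies** $\dot d$ on $\{\alpha\}\times b$ if, for every $\beta\in b$, some member of $W(\alpha,\beta)$ is a subset of $s$.

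For $\xi<\kappa^+$ put $H_\xi=H(|V_{\kappa+\omega+\xi}|^+)$. Then $H_\zeta\in H_\xi$ for $\zeta<\xi$. Fix surjections $e_\xi:\kappa\to\xi+1$. Let $K^\xi_\gamma$ be the set of atoms of height $<\gamma$ whose coordinate is $-1$ or lies in $\xi\cap e_\xi[\gamma]$.

### The recursion

For each $\xi<\kappa^+$ in turn, perform the following five steps. Steps 1 and 2 use the objects produced by Steps 4 and 5 at earlier stages.

**Step 1: ban sets.** Consider sets $\Phi$ of triples $(\rho,\zeta,\tau)$, where $\lambda\le\rho<\kappa$, $\zeta<\xi$, and $\tau$ is a $\zeta$-test. Call $\Phi$ *thin* if, for every $\rho\in[\lambda,\kappa)$, at most $2^{|\rho|}$ of its triples have first entry $\le\rho$. A *$\xi$-ban set* is a set of the form
$$F(\Phi)=\{\mathrm{ban}(\gamma,\zeta):\exists(\rho,\zeta,\tau)\in\Phi\ \ (\rho<\gamma<\kappa\text{ and }\gamma\notin\mathrm{Ref}_\zeta(\tau))\}$$
with $\Phi$ thin.

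A ban set has fewer than $\kappa$ atoms below any given height. By raising first entries and taking unions, we obtain:

$(*)$ Let $F_i$ be $\xi$-ban sets and let $\rho_i\in[\lambda,\kappa)$. Suppose that for each $\rho$ at most $2^{|\rho|}$ indices have $\rho_i\le\rho$. Then $\bigcup_i\{x\in F_i:\mathrm{height}(x)>\rho_i\}$ is a $\xi$-ban set.

In particular, a small union of ban sets is a ban set.

**Step 2: the poset.** $P_\xi$ is ordered by reverse inclusion. It consists of the sets $p$ of atoms of coordinate $<\xi$ such that:

- **(P1)** No two atoms of $p$ conflict. The collapse atoms and picks form a small set. Marks occur at a small set of heights, with at most $|\gamma|$ marks at height $\gamma$. The bans form a $\xi$-ban set.
- **(P2)** If $\mathrm{pick}(\alpha,\zeta)\in p$, then $m_{\alpha,\zeta}$ is defined and $m_{\alpha,\zeta}\subseteq p$.
- **(P3)** If $\alpha<\beta$ and $\mathrm{pick}(\alpha,\zeta),\mathrm{pick}(\beta,\zeta)\in p$, then $p$ certifies $\dot c_\zeta$ on $\{\alpha\}\times\{\beta\}$.

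There are $\kappa$ stems, and the union of two conditions with the same stem is a condition. So $P_\xi$ is $\kappa^+$-c.c., and its colouring names lie in $H(\kappa^+)$.

**Step 3: models.** Choose $w_\xi\subseteq\kappa$ coding $\xi$, $e_\xi$, and the sequence of all $w_\zeta$, $\dot c_\zeta$ and $m_{\alpha,\zeta}$ for $\zeta<\xi$. A **$\xi$-model at $\delta$** is an $M\prec H_\xi$ such that:

- $\lambda,\kappa,w_\xi\in M$ and $M\cap\kappa=\delta<\kappa$;
- the transitive collapse of $M$ is $H(\bar\chi)$ for some regular $\bar\chi<\kappa$.

Its *master condition* $m_M$ consists of the atoms $\mathrm{mark}(\delta,\zeta)$ for $\zeta\in M\cap\xi$, together with all atoms of height $>\delta$ that belong to some $\xi$-ban set in $M$. Each such ban set is determined by its intersection with $K^\xi_\delta$, so there are at most $2^\delta$ of them. Hence $m_M\in P_\xi$ by $(*)$.

**Step 4: tests.** A *$\xi$-test* is a pair $\tau=(C,\langle r_{ij}:i,j<\kappa\rangle)$, where $C$ is club in $\kappa$ and each row $\{r_{ij}:j<\kappa\}$ is predense in $P_\xi$. Two tests *agree at $\gamma$* if
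$$C\cap\gamma=C'\cap\gamma\quad\text{and}\quad r_{ij}\cap K^\xi_\gamma=r'_{ij}\cap K^\xi_\gamma\ \text{ for all }i,j<\gamma.$$
Let $\mathrm{Ref}_\xi(\tau)$ be the set of $\gamma$ such that some $\xi$-model at $\gamma$ contains a $\xi$-test agreeing with $\tau$ at $\gamma$.

**Step 5: choices.** For each $\alpha$ at which there is a $\xi$-model, choose one, say $N$, and put $m_{\alpha,\xi}=m_N$. Choose also a colouring name $\dot c_\xi$ over $P_\xi$ that is forced to be thick. These names are arbitrary until §6.

Finally, put $P=\bigcup_{\xi<\kappa^+}P_\xi$.

### Basic properties

The union of a small directed set of conditions is a condition. If $p\in P$ and $q\le p{\restriction}\zeta$ in $P_\zeta$, then $q\cup p$ is a condition. So each $P_\zeta$ is a complete suborder of all later posets. Also $P_0$ is the Lévy collapse $\mathrm{Col}(\lambda,{<}\kappa)$.

The poset $P$ is $\kappa^+$-c.c. Indeed, let $p_\nu\in P$ for $\nu<\kappa^+$. For $\nu$ of cofinality $\kappa$, choose $\gamma_\nu$ above all heights in $\mathrm{st}(p_\nu)$, and let $x_\nu$ be the part of $p_\nu{\restriction}\nu$ of height $<\gamma_\nu$. Since $|x_\nu|<\kappa$, Fodor's lemma makes $(\gamma_\nu,x_\nu)$ constant on a stationary set. If $\nu<\nu'$ are in this set and $p_\nu\in P_{\nu'}$, then $p_\nu\cup p_{\nu'}$ is a condition.

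The sequences $\langle P_\zeta:\zeta\le\xi\rangle$ and $\langle\mathrm{Ref}_\zeta:\zeta<\xi\rangle$ are definable in $H_\xi$ from $\lambda,\kappa,w_\xi$. The reason is that their definitions refer only to $\zeta$-models with $\zeta<\xi$.

**Lemma 2.** *Every $x\in H_\xi$ belongs to a $\xi$-model. If $M$ is a $\xi$-model at $\delta$, then:*

(a) *$\delta>\lambda$ is inaccessible, and $M$ is closed under sequences of length $<\delta$. The atoms in $M$ of coordinate $<\xi$ are those of $K^\xi_\delta$.*

(b) *If $x\in M$ and $y\subseteq x\cap M$, there is a unique $y^M\in M$ with $y^M\cap M=y$. We call it the* lift *of $y$. Every function from $x\cap M$ to $M$ extends to a function on $x$ that lies in $M$.*

(c) *If $\zeta\in M\cap\xi$, then $M\cap H_\zeta$ is a $\zeta$-model at $\delta$, with master condition $m_M{\restriction}\zeta$.*

(d) *If $\delta\in\mathrm{Ref}_\xi(\tau)$, then $M$ itself contains a $\xi$-test agreeing with $\tau$ at $\delta$.*

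*Proof.* Existence is Magidor's argument. If $j$ witnesses that $\kappa$ is $|H_\xi|$-supercompact, then in the target model $j[H_\xi]$ is a $j(\xi)$-model at $\kappa$ containing $j(x)$. Apply elementarity.

Parts (a)–(c) follow from elementarity and the fact that $H(\bar\chi)$ contains all of its subsets of size $<\bar\chi$.

For (d), elementarity gives $\bar\chi=|V_{\delta+\omega+\bar\xi}|^+$, where $\bar\xi=\mathrm{otp}(\xi\cap e_\xi[\delta])$. So any two $\xi$-models at $\delta$ are isomorphic. The isomorphism fixes $\kappa$ and every ordinal below $\delta$. By uniqueness of lifts it fixes $w_\xi$. Hence it fixes $P_\xi$, $e_\xi$ and every atom in $K^\xi_\delta$. It therefore sends each test to a test agreeing with it at $\delta$. ∎

We will often use that, for $u,v\in M$, the inclusion $u\cap M\subseteq v$ implies $u\subseteq v$.

**Lemma 3.** *Let $M$ be a $\xi$-model at $\delta$.*

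(a) *If $F\in M$ is a $\xi$-ban set, every atom of $F\setminus M$ has height $>\delta$. Hence, for $q\in P_\xi\cap M$, we have $q\setminus M\subseteq m_M$ and $q\cup m_M\in P_\xi$.*

(b) *If a $\xi$-ban set $F$ contains no $\mathrm{ban}(\delta,\zeta)$ with $\zeta\in M$, then $(F\cap M)^M$ is a $\xi$-ban set.*

(c) *Suppose $s,w\le m_M$ in $P_\xi$ and $\mathrm{st}(s)\cap M=\mathrm{st}(w)\cap M$. If $q\in P_\xi\cap M$ and $w\le q$, then $s\cup q$ is a condition.*

*Proof.* (a) Write $F=F(\Phi)$ with $\Phi\in M$ thin. By thinness, every triple of $\Phi$ with first entry below $\delta$ lies in $M$. For such a triple $(\rho,\zeta,\tau)$, the model $M\cap H_\zeta$ witnesses $\delta\in\mathrm{Ref}_\zeta(\tau)$. So $F$ has no atom of height $\delta$, and its lower atoms lie in $M$. The second assertion follows because $\mathrm{st}(q)\subseteq M$.

(b) Write $F=F(\Phi)$ with $\Phi$ thin. If $(\rho,\zeta,\tau)\in\Phi$, $\rho<\delta$ and $\zeta\in M$, then $\delta\in\mathrm{Ref}_\zeta(\tau)$. By Lemma 2(c,d), choose $\tau'\in M$ agreeing with $\tau$ at $\delta$. These tests agree at all smaller ordinals too, so $\mathrm{Ref}_\zeta(\tau')\cap\delta=\mathrm{Ref}_\zeta(\tau)\cap\delta$.

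Let $\Phi'$ be the set of the resulting triples $(\rho,\zeta,\tau')$. For $\lambda\le\rho<\delta$, the part of $\Phi'$ with first entry $\le\rho$ has size at most $2^{|\rho|}<\delta$. So it lies in $M$ and equals the corresponding part of $(\Phi')^M$. By elementarity $(\Phi')^M$ is thin, and by construction $F((\Phi')^M)\cap M=F\cap M$.

(c) We have $\mathrm{st}(q)\subseteq\mathrm{st}(w)\cap M\subseteq s$. The bans of $q$ in $M$ do not conflict with $w$, and hence do not conflict with $s$. The other bans of $q$ belong to $m_M\subseteq s$. ∎

## 4. Residues

Let $M$ be a $\xi$-model and let $s\le m_M$ in $P_\xi$. A **residue** of $s$ is an $r\in P_\xi\cap M$ such that every $q\le r$ in $P_\xi\cap M$ is compatible with $s$.

**Proposition 4.** *For every $\xi<\kappa^+$ and every $\xi$-model $M$, every $p\le m_M$ in $P_\xi$ has a residue.*

We prove this by induction on $\xi$ in §5. Write $R(\xi)$ for the statement at $\xi$.

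If $R(\xi)$ holds and $A\in M$ is predense in $P_\xi$, then $A\cap M$ is predense below $m_M$. Thus $m_M$ is an $M$-generic condition, and it forces $M[G]\cap V=M$. By Lemmas 2 and 3(a), $P_\xi$ then preserves the regularity of $\kappa$.

**Lemma 5.** *Assume $R(\zeta)$ for all $\zeta<\xi$. Let $M$ be a $\xi$-model, let $s\le m_M$ in $P_\xi$, and put $\mathrm{tr}(s)=(s\cap M)^M$.*

(a) *$\mathrm{tr}(s)$ is a condition with stem $\mathrm{st}(s)\cap M$, and $s\le\mathrm{tr}(s)$.*

(b) *If also $R(\xi)$ holds and $s$ is compatible with $q\in P_\xi\cap M$, then $s$ has a residue below both $q$ and $\mathrm{tr}(s)$.*

*Proof.* (a) The set $\mathrm{st}(s)\cap M$ has size less than $M\cap\kappa$. So it lies in $M$ and is the stem of the lift. Clause (P1) follows from Lemma 3(b) and elementarity. Clause (P2) holds because $m_{\alpha,\zeta}\in M$ whenever $\mathrm{pick}(\alpha,\zeta)\in s\cap M$.

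For (P3), take two picks of $s$ in $M$, at coordinate $\zeta$ and heights $\alpha<\beta$. Let $r\subseteq s$ belong to the antichain $W(\alpha,\beta)$ of $\dot c_\zeta$. Extend that antichain to a maximal antichain of $P_\zeta$ lying in $M$. By $R(\zeta)$, the condition $s{\restriction}\zeta$ is compatible with a member of this antichain that lies in $M$. That member must be $r$. So $r\in M$, and $r\subseteq\mathrm{tr}(s)$.

Finally, $s\le\mathrm{tr}(s)$ by Lemma 3(a).

(b) Take $w\le s,q$ and a residue $r$ of $w$. Then $r$ is compatible with $\mathrm{tr}(w)$, and $\mathrm{tr}(w)\le q,\mathrm{tr}(s)$. Any common extension of $r$ and $\mathrm{tr}(w)$ in $M$ is as required. ∎

The next lemma shows that the relations needed for amalgamation are still undecided.

**Lemma 6.** *Assume $R(\zeta)$. Let $N$ be a $\zeta$-model at $\delta$, and let $\dot d\in N$ be a colouring name over $P_\zeta$ forced to be $\chi$-thick. Let $b\in[\kappa\setminus\delta]^{<\chi}$, and let $r$ be a residue of $s\le m_N$.*

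*Then there are $r'\le r$ in $N$ and $\rho<\delta$ with the following property. For every $\alpha\in[\rho,\delta)$ and every $q\le r'$ in $N$, some common extension of $q$ and $s$ certifies $\dot d$ on $\{\alpha\}\times b$.*

*Proof.* Let $E$ be the set of pairs $(q,\alpha)\in(P_\zeta\cap N)\times\delta$ for which no such common extension exists. Let $\dot Z\in N$ name the set
$$\{\alpha:\exists q\in G\ (q,\alpha)\in E^N\}.$$
If the lemma fails, then by elementarity $r$ forces that $\dot Z$ is unbounded in $\kappa$.

Take a generic $G$ containing $r$ and $s$. For $\alpha\in Z\cap\delta$, genericity of $m_N$ gives $q\in G\cap N$ with $(q,\alpha)\in E$. Then $d(\alpha,\beta)=0$ for some $\beta\in b$. Otherwise, since $b$ is small, $G$ would contain a certifying extension of $q$ and $s$. Thus $b$ covers $Z\cap\delta$.

By thickness and the elementarity of $N[G]$, there is $\gamma<\delta$ such that no member of $[\kappa\setminus\gamma]^{<\chi}$ covers $Z\cap\gamma$. This is a contradiction. ∎

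The bans serve to push marks and picks into prescribed clubs.

**Lemma 7.** *Assume $R(\zeta)$ for all $\zeta<\xi$. For each $\zeta<\xi$, let $\dot D_\zeta$ be a $P_\zeta$-name for a club in $\kappa$. There is a $\xi$-ban set $F$ with the following property. Suppose that $t\in P_\xi$, $\zeta\in\xi\cap e_\xi[\gamma]$, and*

- *$t$ contains $\mathrm{mark}(\gamma,\zeta)$ or $\mathrm{pick}(\gamma,\zeta)$;*
- *$m_N\subseteq t$ for some $\zeta$-model $N$ at $\gamma$;*
- *$t$ contains every atom of $F$ of height $\ge\gamma$ and coordinate $\le\zeta$.*

*Then $t{\restriction}\zeta\Vdash\gamma\in\dot D_\zeta$.*

*Proof.* For each $\zeta$ and $i<\kappa$, let $\langle r^\zeta_{ij}:j<\kappa\rangle$ list a maximal antichain of conditions deciding $\min(\dot D_\zeta\setminus i)$, with repetitions allowed. Let $v^\zeta_{ij}$ be the decided value. Choose a club $C_\zeta$ such that, for $\gamma\in C_\zeta$ and $i,j<\gamma$:

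- $v^\zeta_{ij}<\gamma$;
- every atom of $r^\zeta_{ij}\setminus K^\zeta_\gamma$ is a ban of height $\ge\gamma$.

This is possible because a condition has a stem of size $<\kappa$, and fewer than $\kappa$ bans below each height.

Put $\tau_\zeta=(C_\zeta,\langle r^\zeta_{ij}\rangle)$ and $\rho_\zeta=\max(\lambda,\min e_\xi^{-1}\{\zeta\})$. Let $F$ consist of $F(\{(\rho_\zeta,\zeta,\tau_\zeta):\zeta<\xi\})$ together with, for all $\zeta,i,j$, the bans of $r^\zeta_{ij}$ of height $>\max(\rho_\zeta,i,j)$. It is a ban set by $(*)$.

Let $t,\zeta,\gamma,N$ be as stated. Then $\rho_\zeta<\gamma$ and $\mathrm{ban}(\gamma,\zeta)\notin F$, so $\gamma\in\mathrm{Ref}_\zeta(\tau_\zeta)$. By Lemma 2(d), take a test $(C',\langle r'_{ij}\rangle)\in N$ agreeing with $\tau_\zeta$ at $\gamma$. Since $C'$ is unbounded in $\gamma$, we have $\gamma\in C_\zeta$.

Fix $i<\gamma$. By genericity of $m_N$, every extension of $t{\restriction}\zeta$ has an extension $w\le r'_{ij}$ for some $j<\gamma$. The atoms of $r^\zeta_{ij}$ in $K^\zeta_\gamma$ lie in $r'_{ij}$. Its other atoms lie in $F$ and have height $\ge\gamma$, so they lie in $t{\restriction}\zeta$. Hence $w\le r^\zeta_{ij}$, and $w$ forces that $\dot D_\zeta$ meets $[i,\gamma)$. So $t{\restriction}\zeta$ forces that $\gamma$ is a limit point of $\dot D_\zeta$. ∎

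## 5. Proof of Proposition 4

Assume $R(\zeta)$ for all $\zeta<\xi$. Fix a $\xi$-model $M$ at $\delta$ and $p\le m_M$ in $P_\xi$. Write $e=e_\xi$ and $K_\gamma=K^\xi_\gamma$.

### 5.1. Auxiliary models and clubs

Choose a continuous increasing chain $\langle X_\gamma:\gamma\le\delta\rangle$ of elementary submodels of a large $H(\Theta)$ such that:

- $\lambda\cup\{\lambda,\kappa,w_\xi,M,p\}\subseteq X_0$;
- $\gamma\subseteq X_\gamma$, and $|X_\gamma|<\delta$ for $\gamma<\delta$;
- every small sequence from $X_\gamma$ belongs to $X_{\gamma+1}$.

Finitely many further parameters may be put into $X_0$. Write $X=X_\delta$, and let $C$ be the club $\{\gamma<\delta:X_\gamma\cap\delta=\gamma\}$.

Small members of $X_\gamma$ are subsets of $X_\gamma$. If $\gamma\in(\lambda,\delta]$ is inaccessible, then $X_\gamma$ is closed under small sequences. For $\gamma\in C\cup\{\delta\}$, elementarity gives
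$$X_\gamma\cap M\cap(\xi+1)=e[\gamma],\qquad e_\zeta[\gamma]=e[\gamma]\cap(\zeta+1)\ \text{ for }\zeta\in e[\gamma].\tag{1}$$
If this $\gamma$ is also inaccessible, then
$$\mathrm{st}(w)\cap K_\gamma\in X_\gamma\quad\text{for every }w\in P_\xi.\tag{2}$$
Indeed, the set in (2) has size $<\gamma$, so it is contained in $K_\rho$ for some $\rho<\gamma$. The power set of $K_\rho$ belongs to $X_\gamma$ and has size $<\delta$, so it is a subset of $X_\gamma$.

For $\zeta\in M\cap(\xi+1)$ put
$$Q_\zeta=P_\zeta\cap M,\qquad S_\zeta=\{s\in P_\zeta\cap X:s\le m_M{\restriction}\zeta\}.$$

Now let $\zeta\in M\cap\xi$. The poset $Q_\zeta$ is $\lambda$-closed. It preserves the regularity of $\delta$: the corresponding statement holds in the transitive collapse of $M$ by $R(\zeta)$, and that collapse contains all the relevant names.

A *$\zeta$-request* is a pair $(\dot d,b)\in X$ such that, for some $\chi\le\lambda$:

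- $\dot d\in M$ is a colouring name over $P_\zeta$ forced to be $\chi$-thick;
- $b\in[\kappa\setminus\delta]^{<\chi}$.

Let $g\subseteq Q_\zeta$ be generic over $V$. Call $s\in S_\zeta$ **alive** if $g$ contains a residue of $s$ for the model $M\cap H_\zeta$. By Lemma 5(b), this implies $\mathrm{tr}(s)\in g$.

**Lemma 8.** *Let $s$ be alive.*

(a) *If $u$ is a small set of picks contained in a member of $g$, then some alive $s'\le s$ includes $u$.*

(b) *For every $\zeta$-request $(\dot d,b)$ there is $\rho<\delta$ such that, for each $\alpha\in[\rho,\delta)$, some alive $s'\le s$ certifies $\dot d$ on $\{\alpha\}\times b$.*

*Proof.* For (a), choose a residue $r'\in g$ of $s$ that includes $u$. For (b), use density to choose $r'\in g$ and $\rho$ as in Lemma 6, and fix $\alpha\in[\rho,\delta)$.

In either case, each $q\le r'$ in $Q_\zeta$ has a common extension $w$ with $s$ that has the desired inclusion or certification property. By (2) and elementarity, there is $s'\in S_\zeta$ below $s$ with the same property and with $\mathrm{st}(s')\cap M=\mathrm{st}(w)\cap M$.

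By Lemma 3(c), $s'$ is compatible with $q$. By Lemma 5(b), it has a residue below $q$. So residues of suitable conditions $s'$ are dense below $r'$, and $g$ contains one. ∎

In $V[g]$, fix functions choosing the witnesses $s'$ and $\rho$ in Lemma 8. Since $\delta$ is regular there, the set
$$D_\zeta=\{\gamma\in C:X_\gamma\text{ is closed under these functions}\}$$
is club in $\delta$. Fix a $Q_\zeta$-name $\dot D_\zeta$ for it, coded as a subset of $Q_\zeta\times\delta$.

By Lemma 2(b), these names lift to a sequence in $M$, indexed by all $\zeta<\xi$, of $P_\zeta$-names for clubs in $\kappa$. For $t\in Q_\zeta$ and $\gamma<\delta$, elementarity shows that $t$ forces $\gamma$ into the lifted club exactly when $t\Vdash_{Q_\zeta}\gamma\in\dot D_\zeta$.

Apply Lemma 7 to the lifted sequence. By elementarity we may take the resulting ban set $F$ in $M$. Fix this $F$.

### 5.2. Amalgamation

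For a condition $s$, put $b_\zeta(s)=\{\beta\ge\delta:\mathrm{pick}(\beta,\zeta)\in s\}$. A **task** of a pair $(s,t)$ is an atom $\mathrm{pick}(\alpha,\zeta)\in t$ such that $s$ does not certify $\dot c_\zeta$ on $\{\alpha\}\times b_\zeta(s)$.

For $\nu\in M\cap(\xi+1)$, a **$\nu$-state** is a triple $(s,t,\eta)$ with $s\in S_\nu$, $t\in Q_\nu$ and $\lambda<\eta\le\delta$, such that:

- **(S1)** $s\cap M\subseteq t$, and $t$ contains every atom of $F$ of height $\ge\eta$ and coordinate $<\nu$.
- **(S2)** $s\in X_\gamma$ for every inaccessible $\gamma\in[\eta,\delta]$. Every coordinate in $M$ at which $s$ has a pick lies in $e[\eta]$.
- **(S3)** Every task of $(s,t)$ has height $\ge\eta$.

Three facts follow directly from the definition.

- The coordinate of every task lies in $e[\eta]$.
- If $\zeta\in\nu\cap e[\eta]$, then $(s{\restriction}\zeta,t{\restriction}\zeta,\eta)$ is a $\zeta$-state.
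- Given a small sequence of $\nu$-states in which $s_i,t_i$ decrease and $\eta_i$ increases, $(\bigcup s_i,\bigcup t_i,\sup\eta_i)$ is a $\nu$-state.

**Lemma 9.** *Let $(s,t,\eta)$ be a state. Suppose $\mathrm{pick}(\alpha,\zeta)\in t$, where $\alpha\ge\eta$ and $\zeta\in e[\eta]$. Then $\alpha$ is an inaccessible member of $C$. For every $\varepsilon\in e[\eta]$ with $\varepsilon\le\zeta$,*
$$t{\restriction}\varepsilon\Vdash_{Q_\varepsilon}\alpha\in\dot D_\varepsilon.$$
*If moreover $\varepsilon<\zeta$, then $\mathrm{mark}(\alpha,\varepsilon)\in t$. In particular, distinct tasks have distinct heights.*

*Proof.* By (P2), $m_N\subseteq t$ for some $\zeta$-model $N$ at $\alpha$. So $\alpha$ is inaccessible. The choice of $F$ gives the displayed statement for $\varepsilon=\zeta$, and hence $\alpha\in C$.

If $\varepsilon\in e[\eta]\cap\zeta$, then (1) gives $\varepsilon\in e_\zeta[\alpha]\subseteq N$. So $t$ contains $\mathrm{mark}(\alpha,\varepsilon)$ and includes the master condition of $N\cap H_\varepsilon$. The choice of $F$ applies again.

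The last assertion holds because a mark and a pick with the same height and coordinate conflict. ∎

**Lemma 10 (one step).** *Let $(s,t,\eta)$ be a $\nu$-state. Suppose that:*

- *$\mathrm{pick}(\alpha,\zeta)\in t$, with $\alpha\ge\eta$ and $\zeta\in e[\eta]$;*
- *the two conditions in every $\zeta$-state are compatible;*
- *$(\dot d,b)\in X_\alpha$ is a $\zeta$-request;*
- *$\alpha<\alpha'\le\delta$, and either $\alpha'=\delta$ or $\mathrm{pick}(\alpha',\zeta')\in t$ for some $\zeta'\in e[\eta]$ with $\zeta'\ge\zeta$.*

*Then there are $s'\le s$ in $S_\nu$ and $t'\le t$ in $Q_\nu$, unchanged at coordinates $\ge\zeta$, such that:*

- *$s'$ certifies $\dot d$ on $\{\alpha\}\times b$;*
- *$(s',t',\alpha')$ satisfies (S1) and (S2);*
- *no task of $(s',t')$ has both coordinate $<\zeta$ and height $<\alpha'$.*

*Proof.* The conditions $s{\restriction}\zeta$ and $t{\restriction}\zeta$ are compatible. By Lemma 5(b), we can take a generic $g\subseteq Q_\zeta$ that contains $t{\restriction}\zeta$ and makes $s{\restriction}\zeta$ alive. By Lemma 9, $\alpha\in D_\zeta$ and $\alpha'\in D_\zeta\cup\{\delta\}$.

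Both $s{\restriction}\zeta$ and the request lie in $X_\alpha$. So the bound $\rho$ chosen for them in Lemma 8(b) is below $\alpha$. By the closure of $X_{\alpha'}$, there is an alive $s_0\le s{\restriction}\zeta$ in $X_{\alpha'}$ that certifies $\dot d$ on $\{\alpha\}\times b$.

Build decreasing sequences $\langle s_n\rangle$ and $\langle t_n\rangle$ of length $\omega$. Given an alive $s_n\in X_{\alpha'}$, choose $t_n\in g$ below $t{\restriction}\zeta$, $\mathrm{tr}(s_n)$ and the earlier $t_k$. Let $u_n$ be the set of picks in $t_n\cap K_{\alpha'}$. Then $u_n\in X_{\alpha'}$ by (2). By Lemma 8(a) and the closure of $X_{\alpha'}$, choose an alive $s_{n+1}\le s_n$ in $X_{\alpha'}$ that includes $u_n$.

Both sequences lie in $V$, because $Q_\zeta$ is countably closed. Put
$$s'=s\cup\bigcup_n s_n,\qquad t'=t\cup\bigcup_n t_n.$$
Then $s'\in X_{\alpha'}$, $t'\in M$ and $s'\cap M\subseteq t'$. Together with (1), this gives (S1) and (S2).

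Suppose a task of $(s',t')$ has coordinate $<\zeta$ and height $<\alpha'$. By (S2) it lies in $K_{\alpha'}$. So it lies in some $u_n$, and hence in $s'$. Clause (P3) for $s'$ then shows that it is not a task. ∎

**Lemma 11 (amalgamation).** *For every $\nu\in M\cap(\xi+1)$, the two conditions in every $\nu$-state are compatible.*

*Proof.* We use induction on $\nu$.

First suppose that $(s,t,\eta)$ has no tasks. We claim that $s\cup t$ is a condition. Its atoms in $M$ all lie in $t$, by (S1). Its other atoms all lie in $s$, by Lemma 3(a). Conflicting atoms are either both in $M$ or both outside $M$, so there is no conflict. The only new instances of (P3) pair some $\mathrm{pick}(\alpha,\zeta)\in t$ with some $\beta\in b_\zeta(s)$. These hold because there are no tasks. The remaining clauses are immediate.

If there is a task, let $\mathrm{pick}(\alpha,\zeta)$ be the one of least height. Let $\alpha'$ be the least height above $\alpha$ of a task of coordinate $\ge\zeta$, or $\delta$ if there is none. The request $(\dot c_\zeta,b_\zeta(s))$ lies in $X_\alpha$ by (S2). By the induction hypothesis, Lemma 10 applies and gives $s',t'$.

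Every task of $(s',t')$ of coordinate $\ge\zeta$ is a task of $(s,t)$ other than $\mathrm{pick}(\alpha,\zeta)$. It therefore has height $\ge\alpha'$. So $(s',t',\alpha')$ is a state.

Repeat this operation as long as there are tasks, taking unions at limit stages. We claim that the process stops before stage $\lambda$. Otherwise it produces states $(s_i,t_i,\eta_i)$ and treats picks $x_i\in t_i$ of strictly increasing heights, for all $i<\lambda$. For limit $i$, the pick $x_i$ already belongs to $t_j$ for some $j<i$. By Fodor's lemma, a single $t_j$ contains $\lambda$ picks. This contradicts (P1).

So we reach a state with no tasks. The union of its two conditions extends both original conditions. ∎

### 5.3. The reflected copy

**Lemma 12.** *There are $r\in Q_\xi$ and $\eta\in C$ such that, for every $q\le r$ in $Q_\xi$, there is a $\xi$-state $(s,t,\eta)$ with $s\le p$ and $t\le q$.*

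*Proof.* Let $U=\{\mathrm{st}(w)\cap M:w\in P_\xi,\ w\le p\}$. Choose a function $u\mapsto s_u$ on $U$, lying in $X_0$, such that $s_u\le p$ and $\mathrm{st}(s_u)\cap M=u$. By Lemma 2(b), there is a function $T\in M$ on $U^M$ with $T(u)=\mathrm{tr}(s_u)$ for $u\in U$.

Consider the following statement about a pair $(r,\eta)$. All its parameters lie in $M$.

> $r\in P_\xi$, and $\eta\in C^M$ is inaccessible. The condition $r$ contains every atom of $F$ of height $\ge\eta$. For every $w\le r$ in $P_\xi$, the set $u=\mathrm{st}(w)\cap K_\eta$ lies in $U^M$, and $w\cup T(u)$ is a condition.

The pair $(p,\delta)$ satisfies it. Indeed, $\delta$ is a limit point of the club $C^M$. The assertion about $F$ follows from Lemma 3(a). The last assertion follows from Lemma 3(c), since $s_u\le T(u)$ and $\mathrm{st}(s_u)\cap M=\mathrm{st}(w)\cap M$. By elementarity, some pair $(r,\eta)\in M$ satisfies the statement.

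Given $q\le r$ in $Q_\xi$, put
$$u=\mathrm{st}(q)\cap K_\eta,\qquad s=s_u,\qquad t=q\cup T(u).$$
Here $u\in U^M\cap M=U$. Clause (S1) holds by construction. By (2), $u\in X_\eta$, so $s\in X_\eta$, and (S2) follows from (1).

A task of height $<\eta$ would have its coordinate in $e[\eta]$. It would therefore lie in $\mathrm{st}(t)\cap K_\eta=u\subseteq s$. This is impossible by (P3) for $s$. So (S3) holds. ∎

By Lemmas 11 and 12, $r$ is a residue of $p$. This proves Proposition 4. ∎

## 6. Proof of (A) and (C)

Every $P_\xi$ preserves the regularity of $\kappa$. By the $\kappa^+$-c.c., so does $P$. Since $P$ is $\lambda$-directed closed and includes the Lévy collapse, it forces $\kappa=\lambda^+$ and $\lambda^{<\lambda}=\lambda$.

For generic $G\subseteq P$, write $G_\zeta=G\cap P_\zeta$ and
$$A_\zeta=\{\alpha:\mathrm{pick}(\alpha,\zeta)\in\textstyle\bigcup G\}.$$
By (P3), $A_\zeta$ is $1$-homogeneous for $c_\zeta$.

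**Lemma 13.** *Every $p\in P_\zeta$ has an extension in $P_{\zeta+1}$ forcing that $A_\zeta$ is unbounded in $\kappa$.*

*Proof.* Take a $(\zeta+1)$-model $M$ at $\delta$ containing $p$, and put $q=p\cup m_M$. Take another $(\zeta+1)$-model containing $q$ and $\delta$, and say it is at $\beta$. Then $m_{\beta,\zeta}$ is defined, by Lemma 2(c).

The stem of $q$ lies below height $\beta$. By Lemma 3(a), $q$ has no atom of height $\beta$. Hence
$$q\cup m_{\beta,\zeta}\cup\{\mathrm{pick}(\beta,\zeta)\}$$
is a condition. It forces that $A_\zeta\in M[G_{\zeta+1}]$, that $M[G_{\zeta+1}]\cap\kappa=\delta$, and that $A_\zeta\not\subseteq\delta$. So it forces $A_\zeta$ to be unbounded. ∎

The *trivial name* is the colouring name all of whose antichains are $\{\emptyset\}$. It names the constant colouring $1$, and every condition certifies it.

**Lemma 14.** *Suppose $\lambda=\mu^+$, where $\theta=\mathrm{cf}(\mu)<\mu$. Suppose that $\dot c_\zeta$ is the trivial name, and that $\dot d$ is a colouring name over $P_\zeta$ forced to be $\mu$-thick.*

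*In $V[G_{\zeta+1}]$, assume $A_\zeta$ is unbounded, and cut it into consecutive blocks $\langle a_\iota:\iota<\kappa\rangle$ of order type $\theta$. For $\iota<\iota'$ define*
$$d^*(\iota,\iota')=1\iff d(\alpha,\min a_{\iota'})=1\text{ for some }\alpha\in a_\iota.$$
*Then $d^*$ is thick in $V[G_{\zeta+1}]$.*

*Proof.* Put $\xi=\zeta+1$. Suppose $p_0\in P_\xi$ forces that $A_\zeta$ is unbounded and that $\dot Z$ is a counterexample to thickness. Take a $\xi$-model $M$ at $\delta$ containing $p_0,\dot Z,\dot d$.

Extend $p_0\cup m_M$ to decide a small set covering $\dot Z\cap\delta$, together with the minima of the corresponding blocks. This gives $p\le p_0,m_M$ and a small $b\subseteq\kappa\setminus\delta$ such that
$$p\Vdash\forall\iota\in\dot Z\cap\delta\ \ \exists\beta\in b\ \ \dot d[\dot a_\iota\times\{\beta\}]=\{0\}.\tag{3}$$
Write $b=\bigcup_{i<\theta}b^i$ with $|b^i|<\mu$. Carry out §5 for $M$ and $p$, with $\dot d$ and $\langle b^i:i<\theta\rangle$ in $X_0$. Let $r,\eta$ be given by Lemma 12. Since $\zeta\in X_0\cap M$, we have $\zeta\in e[\eta]$.

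The residue $r$ is compatible with $p_0$. Working in $M$, find $q\le r,p_0$, an ordinal $\iota\ge\eta$, and an increasing sequence $\langle\alpha_i:i<\theta\rangle$ such that:

- $q$ forces $\iota\in\dot Z$ and $\dot a_\iota=\{\alpha_i:i<\theta\}$;
- $q$ contains every $\mathrm{pick}(\alpha_i,\zeta)$.

Then $\eta\le\iota\le\alpha_0$, and all these ordinals are below $\delta$.

Start with a state $(s,t,\eta)$ with $s\le p$ and $t\le q$. For each $i<\theta$ in turn, apply Lemma 10 with $\alpha=\alpha_i$, $\alpha'=\alpha_{i+1}$ and the request $(\dot d,b^i)$. Its compatibility hypothesis holds by Lemma 11. There are no tasks at the trivial coordinate $\zeta$, so each application yields a state. Take unions at limit stages, including $\theta$.

By Lemma 11, the two final conditions have a common extension. It forces that $\iota\in\dot Z\cap\delta$, and that for each $\beta\in b$ some $\alpha\in\dot a_\iota$ has $\dot d(\alpha,\beta)=1$. This contradicts (3). ∎

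**Choice of the names.** Divide the coordinates into consecutive triples $\zeta,\zeta+1,\zeta+2$. Using $2^\kappa=\kappa^+$ and the chain condition, assign to each triple a colouring name $\dot f$ over $P_\zeta$, so that every colouring name over $P$ is assigned to cofinally many triples. Make the choices in Step 5 as follows.

- $\dot c_\zeta$ names $f$ if $f$ is thick in $V[G_\zeta]$, and the constant colouring $1$ otherwise.
- $\dot c_{\zeta+1}$ is the trivial name.
- If $\lambda$ is not the successor of a singular cardinal, $\dot c_{\zeta+2}$ is trivial.
- If $\lambda=\mu^+$ with $\mu$ singular, let $\dot d$ name $f$ if $f$ is $\mu$-thick in $V[G_{\zeta+1}]$, and the constant colouring $1$ otherwise. Let $\dot c_{\zeta+2}$ name the colouring $d^*$ derived from $A_{\zeta+1}$ if that set is unbounded, and the constant colouring $1$ otherwise.

The last name is forced to be thick, by Lemma 14 applied at coordinate $\zeta+1$. That application uses only the earlier stages of the recursion.

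Every condition lies in some $P_\zeta$. So, by three applications of Lemma 13 and density, every colouring $f\in V[G]$ is assigned to a triple for which $A_\zeta$, $A_{\zeta+1}$ and $A_{\zeta+2}$ are all unbounded. Given $f$, fix such a triple.

**Proof of (A).** If $f$ is thick in $V[G]$, it is thick in $V[G_\zeta]$. Then $c_\zeta=f$, and $A_\zeta$ is a $1$-homogeneous set of size $\kappa$. ∎

**Proof of (C).** Suppose $f$ witnesses $\mathrm{Pr}_1(\kappa,\kappa,2,\mu)$. By Lemma 1 it is $\mu$-thick in $V[G]$, and hence in $V[G_{\zeta+1}]$. So $A_{\zeta+2}$ is $1$-homogeneous for $f^*$.

The blocks $a_\iota$ of $A_{\zeta+1}$ with $\iota\in A_{\zeta+2}$ are $\kappa$ pairwise disjoint sets of order type $\mathrm{cf}(\mu)<\mu$. Any two of them satisfy $1\in f[a_\iota\times a_{\iota'}]$. So no pair has constant colour $0$, a contradiction. ∎

Together with §2, this completes the proof of the Theorem.
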